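# A Quasi-Polynomial Time Algorithm for Learning Polytopes from Log-Concave Samples via High-Order Cumulants

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of learning a high-dimensional polytope from random points inside it. We give an algorithm which, given samples from an unknown log-concave function restricted to an unknown polyhedron with $m$ facets in $\mathbb R^d$, runs in time $\exp(\mathrm{polylog}(md/\epsilon))$ and recovers the polyhedron up to relative error $\epsilon$. In particular, the uniform distribution on any polytope with $\mathrm{poly}(d)$ facets can be learned in quasi-polynomial time. This answers, up to the gap between polynomial and quasi-polynomial time, a question of Goyal and Rademacher. The same running time suffices to learn intersections of $m$ halfspaces under every log-concave distribution, and to learn Gaussians truncated to an unknown polyhedron of arbitrarily small probability. The algorithm rests on a structural property of log-concave distributions: the normal of any facet that carries noticeable mass is correlated with a cumulant tensor of polylogarithmic order. For the general problem, superpolynomial complexity is unavoidable in the statistical query model.

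## 1 Introduction

We begin with the class of distributions studied in this paper.

**Definition 1 (Log-concave Function).** A function $f:\mathbb R^d\to[0,\infty)$ is *log-concave* if $\log f$ is concave, where $\log 0=-\infty$. If $K$ is convex and $0<\int_K f<\infty$, we write $f_K=f\mathbf 1_K/\int_K f$ for the log-concave density obtained by restricting $f$ to $K$.

The standard estimator of a log-concave density is the maximum likelihood estimator (MLE). Axelrod, Diakonikolas, Sidiropoulos, Stewart and Valiant [ADSSV19] showed how to compute it in time polynomial in the dimension $d$ and the number $n$ of samples. This does not yet give an efficient learning algorithm in high dimensions, because $n$ must be exponential in $d$. For the whole class this is true of every estimator [KDR19]. For the MLE it is true even when the target is uniform on a cube: the MLE is supported on the convex hull of the samples [CSS10], and the hull fills a vanishing fraction of the cube unless $n$ is exponential [DFM92].

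No such statistical barrier exists for targets with a short description. The basic examples are uniform distributions on polytopes with polynomially many facets, for which polynomially many samples suffice by a VC argument. Here the obstacle is computational:

> *Can a polytope with few facets in $\mathbb R^d$ be learned efficiently from random points inside it?*

This line of work starts with Frieze, Jerrum and Kannan [FJK96], and the question was raised for general polytopes by Goyal and Rademacher [GR09]. Efficient algorithms are known for special shapes, notably parallelepipeds [FJK96] and simplices [AGR13]. For general polytopes with $\mathrm{poly}(d)$ facets, we know of no earlier algorithm running in time $\exp(d^{o(1)})$.

### 1.1 Our Results and Techniques

Our main result is a quasi-polynomial time algorithm for this problem. It does not need the samples to be uniform.

**Theorem 1 (Main Result).** *There is an algorithm with the following guarantee. Let $f$ be a log-concave function on $\mathbb R^d$, and let $K$ be an intersection of at most $m$ halfspaces with $0<\int_K f<\infty$. Given $m\ge1$, $0<\epsilon<1/2$ and samples from $f_K$, the algorithm runs in time $\exp(\log^{O(1)}(md/\epsilon))$. With probability at least $9/10$, it outputs a polytope $\widehat K$, as a list of halfspaces, such that*
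$$\int_{\widehat K\triangle K}f\;\le\;\epsilon\int_K f .$$

The algorithm is not told $f$. It needs no margin, no conditioning of the facet normals, and no lower bound on the mass of $K$. The output may have quasi-polynomially many facets. Our proof gives the exponent $35$ for the logarithm, which we have not tried to optimize.

Theorem 1 has three consequences, proved in Appendix A. In each, the running time is $\exp(\log^{O(1)}(md/\epsilon))$ and the success probability is at least $4/5$.

**Corollary 1 (Uniform Distributions).** *The uniform distribution on a polytope with $m$ facets can be learned to total variation distance $\epsilon$.*

**Corollary 2 (Intersections of Halfspaces).** *Under any unknown log-concave density, an intersection of $m$ halfspaces can be learned to error $\epsilon$ from labeled examples. The hypothesis is an intersection of halfspaces.*

**Corollary 3 (Truncated Gaussians).** *Let $f(x)=\exp(\langle a,x\rangle-x^\top Ax/2)$, with $a$ and $A\succeq0$ unknown, and let $K$ be an unknown intersection of $m$ halfspaces. Then $f_K$ can be learned to total variation distance $\epsilon$.*

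In Appendix B we show that no statistical query algorithm achieves the guarantee of Theorem 1 with polynomial complexity. That bound uses an unknown $f$, so polynomial time remains possible for uniform samples.

**Technical Overview.** Put the sample distribution $X$ in nearly isotropic position. If a facet with unit normal $u$ carries inverse polynomial mass near it, then it lies within logarithmic distance of the mean. So $\langle u,X\rangle$ has variance about one and is bounded above by a logarithmic quantity. This is the only property of a facet that we use.

The first difficulty is to turn this property into a signal that can be searched for. Low-order moments do not suffice, since the facet may change them only slightly while other facets change them a great deal. We use the cumulant tensors $\kappa_k$ of polylogarithmic order instead, and prove two estimates.

- A one-sided bound on $\langle u,X\rangle$ forces $|\kappa_k(u,\dots,u)|\ge k!/\mathrm{polylog}^k$ for some $k$ between $\log d$ and $\mathrm{polylog}$ (Lemma 2).
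- The Poincaré inequality bounds the norm of the *entire* tensor by $\sqrt d\,k!\,\mathrm{polylog}^k$ (Lemma 1).

The factor $\sqrt d$ occurs once, whereas for moment tensors it is raised to a power proportional to $k$. For $k\ge\log d$ it is therefore harmless, and $u^{\otimes k}$ has correlation $\mathrm{polylog}^{-k}$ with $\kappa_k$. We never need to understand how different facets interact. Contracting such a tensor with random Gaussian vectors gives, with inverse quasi-polynomial probability, a vector whose correlation with $u$ is $1/\mathrm{polylog}$ (Lemma 3).

The second difficulty is that this correlation is far too weak, since we need $u$ to inverse polynomial accuracy. Suppose we have an estimate $v$ with $|u-v|\le\alpha$. We keep only the samples in a cap orthogonal to $v$, of depth $\alpha$ times a logarithm. The restricted distribution is still log-concave. On it, the *error direction* $(u-v)/|u-v|$ is bounded above by a logarithmic quantity, because every sample lies below the true facet and above the base of the cap. The same argument thus finds a vector correlated with the error, and a step along it shrinks $\alpha$. After polylogarithmically many steps we reach $u$.

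Repeating this random process gives a quasi-polynomial list that contains approximations to all facets of noticeable mass. We intersect those candidates that are consistent with the data. Prékopa's theorem shows that the missed facets do not matter.

### 1.2 Related Work

Log-concave density estimation is by now well understood in fixed dimension; see [CSS10, KDR19] and the survey [Sam25]. The algorithm of [ADSSV19] solves the likelihood problem on any input, and its learning guarantee inherits the exponential sample complexity of the MLE. Our result is complementary. It applies to a smaller class, for which samples and time are both quasi-polynomial in $d$.

Learning intersections of halfspaces from labeled examples has a long history. Under log-concave distributions, Vempala's algorithm [Vem10] takes time exponential in $m$. The recent algorithm of Patel and Vempala [PV26], for polyhedra with a margin, is subexponential in $d$. Under the Gaussian distribution, Klivans, O'Donnell and Servedio [KOS08] obtain time $d^{\log m\cdot\mathrm{poly}(1/\epsilon)}$. Corollary 2 gives quasi-polynomial time for every log-concave distribution, with an exponent that is polylogarithmic in $1/\epsilon$. Algorithms for Gaussians truncated to general unknown sets [KTZ19, LMZ24] assume that the set has probability bounded below, and their exponents are polynomial in $1/\epsilon$.

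Several ingredients of our proof have earlier sources. Bounding cumulants through Appell polynomials is a known technique, central to the recent proofs of the Kannan–Lovász–Simonovits conjecture [BKL26, BK26]. We need only its easy direction. Lemma 2 is a quantitative relative of Marcinkiewicz's theorem [Mar39]. Extracting tensor components with products of random linear forms goes back at least to Barak, Kelner and Steurer [BKS15]. Restricting to a band around the current hypothesis is the localization idea of margin-based learning [ABL17].

## 2 Preliminaries

**Notation.** The letters $c,C$ denote positive universal constants that may change from line to line. We write $|\cdot|$ for the Euclidean norm and $\|T\|$ for the Hilbert–Schmidt norm of a tensor. For a symmetric tensor $T$ of order $k$, the vector $T(v_1,\dots,v_{k-1},\cdot)$ is its contraction with $v_1,\dots,v_{k-1}$. We work in the real-arithmetic model.

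The cumulant tensor $\kappa_k(X)$ is the $k$-th derivative at $0$ of $z\mapsto\log\mathbb Ee^{\langle z,X\rangle}$. Thus $\kappa_k(X)(w,\dots,w)$ is the $k$-th cumulant of $\langle w,X\rangle$.

**Log-concave Distributions.** We use the following standard facts.

**Fact 1 ([Pré73]; [LV07, Section 5]).**

(a) *Marginals of log-concave functions are log-concave.*

(b) *A real log-concave random variable $S$ with variance $s^2$ has density at most $1/s$. It satisfies $\Pr[S\ge\mathbb ES]\ge1/e$ and $\Pr[|S-\mathbb ES|\ge ts]\le e^{1-t}$.*

(c) *A log-concave density $p$ on $\mathbb R^d$ with mean zero and identity covariance satisfies $|\log p(x)-\log p(0)|\le d$ for $|x|\le1/9$.*

The Poincaré constant $C_P(X)$ is the least number such that $\mathrm{Var}\,g(X)\le C_P(X)\,\mathbb E|\nabla g(X)|^2$ for all locally Lipschitz $g$.

**Fact 2 ([Kla23]; [GM83]).** *A log-concave $X$ in $\mathbb R^d$ satisfies $C_P(X)\le C\log(2d)\,\|\mathrm{Cov}X\|_{op}$. Moreover, for every $1$-Lipschitz $g$,*
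$$\Pr\big[|g(X)-\mathbb Eg(X)|\ge t\sqrt{C_P(X)}\big]\le Ce^{-ct}.$$

We call $X$ *rounded* if $|\mathbb EX|\le1$ and $I\preceq\mathrm{Cov}X\preceq4I$. By Fact 1(b) and Chebyshev's inequality, the empirical mean and covariance of $O(d^2)$ samples give an affine map that makes a log-concave $X$ rounded with probability $0.99$. Theorem 1 is invariant under affine maps.

**Gaussian Polynomials.**

**Fact 3.** *A polynomial $q$ of degree at most $D$ in jointly Gaussian variables satisfies $\Pr[q\ge\mathbb Eq]\ge9^{-D}/4$.*

Indeed, assume $\mathbb Eq=0$ and $q\neq0$. Hypercontractivity gives $\|q\|_4\le3^{D/2}\|q\|_2$, and Hölder's inequality gives $\|q\|_2^3\le\|q\|_1\|q\|_4^2$. Hence $3^{-D}\|q\|_2\le\|q\|_1=2\mathbb Eq_+\le2\|q\|_2\Pr[q>0]^{1/2}$.

## 3 Bounded Directions and Cumulant Tensors

In this section we show that a direction in which a log-concave distribution is bounded on one side can be detected from its cumulant tensors.

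### 3.1 Upper and Lower Bounds on Cumulants

**Lemma 1.** *If $X$ is log-concave in $\mathbb R^d$ and $k\ge2$, then $\|\kappa_k(X)\|\le\sqrt d\,(k-1)!\,C_P(X)^{k/2}$.*

*Proof.* Define symmetric tensors $\mathcal A_j(x)$ by the expansion near $z=0$
$$\frac{e^{\langle z,x\rangle}}{\mathbb Ee^{\langle z,X\rangle}}=\sum_{j\ge0}\frac{\langle\mathcal A_j(x),z^{\otimes j}\rangle}{j!}.$$
Then $\mathcal A_0=1$, and $\mathbb E\mathcal A_j(X)=0$ for $j\ge1$. For a symmetric tensor $S$ of order $j$, differentiating the expansion in $x_i$ gives
$$\partial_i\langle S,\mathcal A_j(x)\rangle=j\,\langle S(e_i,\cdot),\mathcal A_{j-1}(x)\rangle .$$
Since $\sum_i\|S(e_i,\cdot)\|^2=\|S\|^2$, the Poincaré inequality and induction on $j$ yield
$$\mathbb E\langle S,\mathcal A_j(X)\rangle^2\le (j!)^2\,C_P(X)^j\,\|S\|^2 .$$

Next, $\partial_i\log\mathbb Ee^{\langle z,X\rangle}=\mathbb E[X_ie^{\langle z,X\rangle}]/\mathbb Ee^{\langle z,X\rangle}$. Comparing coefficients,
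$$\kappa_k(X)(e_i,\cdot)=\mathbb E[(X_i-\mathbb EX_i)\,\mathcal A_{k-1}(X)].$$
We pair both sides with a unit symmetric tensor and use Cauchy–Schwarz and $\mathrm{Var}X_i\le C_P(X)$. This gives $\|\kappa_k(X)(e_i,\cdot)\|\le(k-1)!\,C_P(X)^{k/2}$. Summing the squares over $i$ completes the proof. ∎

The next lemma provides a large cumulant of order above any prescribed threshold $k_0$. It is important that the upper limit $k_1$ is polynomial in $h$ and $k_0$.

**Lemma 2.** *Let $h\ge1$, let $k_0\ge2$ be an integer, and set $R=6hk_0^2$ and $k_1=\lceil C_0hR^2\rceil$, for a sufficiently large universal constant $C_0$. Let $S$ be a real log-concave random variable with mean $0$ and variance $1$ such that $S\le h$ almost surely. Then there is a $k$ with $k_0<k\le k_1$ and*
$$|\kappa_k(S)|\ge(k-1)!\,(6R)^{-k}.$$

*Proof.* Let $M(z)=\mathbb Ee^{zS}$ and $c_k=\kappa_k(S)/(k-1)!$. Near the origin,
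$$\frac{M'(z)}{M(z)}=\sum_{k\ge2}c_kz^{k-1},\qquad c_2=1 .$$
Let $Q_j(z)=\sum_{k=2}^jc_kz^{k-1}$. Suppose, for a contradiction, that $|c_k|<(6R)^{-k}$ for all $k_0<k\le k_1$. We will show that $Q_{k_0}$ is small on the long interval $[0,R]$.

By Fact 1(b) and the bound $S\le h$, the function $M$ is holomorphic on $\{\mathrm{Re}\,z>-1\}$. Consider the disc $D=\{z:|z-R|\le R+\frac12\}$. On $D$ we have $\mathrm{Re}\,z\ge-\frac12$ and $|z|\le3R$, and so
$$|M|+|M'|\le Ce^{3hR},\qquad |Q_{k_1}-Q_{k_0}|\le\sum_{k>k_0}\frac{(3R)^{k-1}}{(6R)^{k}}\le1 .$$
Lemma 1 and Fact 2, in dimension one, give $|c_k|\le C^k$. As $k_0\le\sqrt R$, it follows that $|Q_{k_0}|\le(CR)^{k_0}\le e^{CR}$ on $D$.

Now put $G=M'-Q_{k_1}M$. This function is holomorphic near $D$, satisfies $|G|\le e^{ChR}$ on $D$, and vanishes to order at least $k_1$ at the origin. Let $\phi$ be a Möbius map from $D$ onto the unit disc with $\phi(0)=0$. The maximum principle, applied to $G/\phi^{k_1}$, gives $|G|\le e^{ChR}|\phi|^{k_1}$ on $D$.

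On the segment from $0$ to the center $R$, the modulus $|\phi|$ increases from $0$ to $R/(R+\frac12)$. Therefore, for $x\in[0,R]$,
$$|G(x)|\le e^{ChR}e^{-k_1/(3R)}\le1,$$
provided $C_0$ is large enough.

For $x\ge0$, Jensen's inequality gives $M(x)\ge1$. We also have $0\le M'(x)/M(x)\le h$, because $\log M$ is convex with zero derivative at $0$, and $S\le h$. Hence, on $[0,R]$,
$$|Q_{k_0}|\le\frac{M'}{M}+\frac{|G|}{M}+|Q_{k_1}-Q_{k_0}|\le h+2\le3h .$$
The polynomial $Q_{k_0}$ has degree less than $k_0$. Markov's inequality for the derivative of a polynomial now gives
$$|Q_{k_0}'(0)|\le\frac{2(k_0-1)^2\cdot3h}{R}<1 .$$
This contradicts $Q_{k_0}'(0)=c_2=1$. ∎

### 3.2 Random Contractions

The following lemma converts an exponentially small correlation between tensors into a much larger correlation between vectors. It assumes no decomposition of the tensor.

**Lemma 3.** *Let $T\ne0$ be a symmetric tensor of order $k\ge2$, let $L\ge1$, and let $w$ be a unit vector with $|T(w,\dots,w)|\ge L^{-k}\|T\|$. Let $y=T(g_1,\dots,g_{k-1},\cdot)$, where the $g_i$ are independent standard Gaussian vectors. Then*
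$$\Pr\Big[\langle y,w\rangle>\frac{|y|}{2L}\Big]\ge\exp(-CkL^2).$$

*Proof.* Let $\Gamma=I+2L^2ww^\top$, and for $0\le j\le k$ define
$$N_j=\big\langle T,(\Gamma^{\otimes j}\otimes I^{\otimes(k-j)})T\big\rangle .$$
Then $N_0=\|T\|^2$ and $N_k\ge(2L^2)^k\,T(w,\dots,w)^2\ge2^kN_0$. So there is a $j\le k-1$ with $N_{j+1}\ge2N_j>0$.

Let $\mathbb Q$ be the law under which the $g_i$ are independent centered Gaussians, with covariance $\Gamma$ for $i\le j$ and covariance $I$ for $i>j$. By the symmetry of $T$,
$$\mathbb E_{\mathbb Q}|y|^2=N_j,\qquad \mathbb E_{\mathbb Q}\big[|y|^2+2L^2\langle y,w\rangle^2\big]=N_{j+1}.$$
Thus $q=\langle y,w\rangle^2-|y|^2/(4L^2)$ has positive mean under $\mathbb Q$. It is a polynomial of degree less than $2k$, so Fact 3 gives $\mathbb Q[q>0]\ge81^{-k}/4$.

Under $\mathbb Q$, the variable $V=\sum_{i\le j}\langle g_i,w\rangle^2$ is $1+2L^2$ times a chi-squared variable with $j$ degrees of freedom. Hence $V\le CkL^2$, except with probability $81^{-k}/8$. The density of the standard Gaussian law with respect to $\mathbb Q$ is at least $e^{-V/2}$. Under the standard law we therefore have $\Pr[q>0]\ge\exp(-CkL^2)$.

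Finally, replacing $g_1$ by $-g_1$ changes the sign of $y$. So $\langle y,w\rangle$ is positive on half of this event. ∎

## 4 Algorithm and Detailed Analysis

We first solve a problem that makes no reference to polytopes: finding the supporting hyperplanes that have noticeable mass close to them.

**Definition 2 (Heavy Pair).** Let $|u|=1$ and $0<\rho,\eta\le1/2$. The pair $(u,b)$ is *$(\rho,\eta)$-heavy* for $X$ if $\langle u,X\rangle\le b$ almost surely and $\Pr[\langle u,X\rangle\ge b-\rho]\ge\eta$.

Throughout this section, $\ell=\log(4d/(\rho\eta))$.

**Theorem 2.** *Let $X$ be log-concave and rounded. There is an algorithm that, given $\rho,\eta$ and samples of $X$, runs in time $\exp(O(\ell^{35}))$ and outputs a list of pairs with the following property. For each $(\rho,\eta)$-heavy pair $(u,b)$, with probability at least $1-\eta$ the list contains a pair $(v,\hat b)$ with $|v-u|\le\rho$ and $|\hat b-b|\le\rho$.*

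The list consists of the outputs of independent runs of Algorithm 1. Its parameters are
$$B=C_1\ell,\quad h=C_2\ell^2,\quad k_0=\lceil\ell\rceil,\quad L=C_3\ell^6,\quad n=\lceil\exp(C_4\ell^{11})\rceil,$$
where $C_1,\dots,C_4$ are large universal constants, chosen in this order. We take $R=O(\ell^4)$ and $k_1=O(\ell^{10})$ as in Lemma 2.

---

**Algorithm 1** GuessFacet$(\rho,\eta)$

1. Choose $\hat b$ uniformly among the multiples of $\rho$ in $[-2,B]$. Set $v\gets0$ and $\alpha\gets1$.
2. While $\alpha>\rho$:
   - (a) Draw $n$ fresh samples and keep those in the cap $A=\{x:\langle v,x\rangle\ge\hat b-B\alpha\}$. If none is kept, go to (e).
   - (b) Let $T_2$ be the orthogonal projection onto the span of the eigenvectors of their empirical covariance with eigenvalue at most $1/5$. For $3\le k\le k_1$, let $T_k$ be their empirical cumulant tensor of order $k$.
   - (c) Choose $k$ uniformly in $\{2,\dots,k_1\}$ and independent standard Gaussian vectors $g_1,\dots,g_{k-1}$. Set $y\gets T_k(g_1,\dots,g_{k-1},\cdot)$.
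   - (d) If $y\ne0$, set $v\gets v+\frac{\alpha}{4L}\frac{y}{|y|}$.
   - (e) Set $\alpha\gets\alpha\sqrt{1-1/(16L^2)}$.
3. Return $(v,\hat b)$.

---

### 4.1 Analysis

#### 4.1.1 Finding the Heavy Pairs

We first record the effect of restricting to a cap.

**Lemma 4.** *Let $X$ be log-concave and rounded, and let $A$ be convex with $\Pr[X\in A]\ge e^{-\ell}$. Let $Y$ have the law of $X$ conditioned on $A$. Then $Y$ is log-concave, and:*

(i) *$|\mathbb EY|\le C\ell^{3/2}$, $\mathrm{Cov}Y\preceq C\ell^3I$ and $C_P(Y)\le C\ell^4$.*

(ii) *If $\mathrm{Var}\langle z,Y\rangle\le|z|^2/4$ for all $z$ in a subspace $E$, then $\dim E\le C\ell^3$.*

*Proof.* By Fact 2, $C_P(X)\le C\ell$. So for every $1$-Lipschitz $g$,
$$\Pr\big[|g(Y)-\mathbb Eg(X)|\ge t\sqrt\ell\,\big]\le\min\{1,Ce^{\ell-ct}\}.$$
Integrating this bound gives
$$\mathbb E\big(g(Y)-\mathbb Eg(X)\big)^2\le C\ell^3. \tag{4.1}$$
Applied to linear functions, (4.1) gives the first two claims of (i). The third then follows from Fact 2.

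For (ii), let $r=\dim E$, and let $g(x)$ be the length of the projection of $x-\mathbb EY$ onto $E$. By assumption, $\mathbb Eg(Y)\le\sqrt r/2$. On the other hand, $\mathbb Eg(X)^2\ge r$ and $\mathrm{Var}\,g(X)\le C\ell$, so $\mathbb Eg(X)\ge\sqrt r-C\sqrt\ell$. Now (4.1) gives $\sqrt r\le C\ell^{3/2}$. ∎

The next lemma is the core of the analysis.

**Lemma 5 (One Iteration).** *Let $(u,b)$ be $(\rho,\eta)$-heavy, and let $|\hat b-b|\le\rho$. Suppose that $|u-v|\le\alpha$ at the start of an iteration of Algorithm 1. Then, with conditional probability at least $\exp(-C\ell^{22})$, the same inequality holds for the new values of $v$ and $\alpha$.*

*Proof.* If $|u-v|<\alpha/2$, the new error is at most $3\alpha/4$ whatever step is taken, and the claim holds. So assume that $\alpha/2\le|u-v|\le\alpha$, and let $w=(u-v)/|u-v|$.

*Step 1: the cap has noticeable mass.* By Fact 1(b), $\Pr[|\langle w,X\rangle|>B-2]\le\eta/2$ when $C_1$ is large. If $\langle u,x\rangle\ge b-\rho$ and $|\langle w,x\rangle|\le B-2$, then, as $\rho<\alpha$,
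$$\langle v,x\rangle\ge\hat b-2\rho-(B-2)\alpha\ge\hat b-B\alpha .$$
Hence $\Pr[X\in A]\ge\eta/2\ge e^{-\ell}$. Let $Y$ be $X$ conditioned on $A$, so that Lemma 4 applies.

*Step 2: the error direction is bounded on the cap.* Almost surely,
$$\langle u-v,Y\rangle\le b-(\hat b-B\alpha)\le(B+1)\alpha .$$
Thus $\langle w,Y\rangle\le2(B+1)$. By Lemma 4(i), for $C_2$ large,
$$\langle w,Y-\mathbb EY\rangle\le h/10\quad\text{almost surely}. \tag{4.2}$$

*Step 3: the estimates are accurate.* We claim that, with probability at least $1/2$, the empirical covariance $\widehat\Sigma$ and the tensors $T_k$ satisfy
$$\|\widehat\Sigma-\mathrm{Cov}Y\|_{op}\le\tfrac1{100},\qquad\|T_k-\kappa_k(Y)\|\le\tfrac12(60R)^{-k}\quad(3\le k\le k_1). \tag{4.3}$$

An entry of $\kappa_k(Y)$ is a linear combination of products of mixed moments whose orders add up to $k$. The absolute values of the coefficients sum to at most $k^{2k}$. By Fact 1(b) and Lemma 4(i), $\mathbb E|Y_i|^j\le(C\ell^2j)^j$ for all $j\ge1$. So (4.3) holds once each of the at most $(d+1)^{k_1}$ mixed moments of order at most $k_1$ is estimated to within $(dk_1\ell)^{-Ck_1}$, which is $\exp(-O(\ell^{11}))$.

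With probability at least $3/4$, at least $\eta n/4$ samples are kept. Given their number, they are independent copies of $Y$. Chebyshev's inequality and a union bound now prove the claim, for $C_4$ large.

*Step 4: some tensor is correlated with $w$.* Assume (4.3). We show that there is a $k\in\{2,\dots,k_1\}$ with
$$T_k\ne0\quad\text{and}\quad|T_k(w,\dots,w)|\ge L^{-k}\|T_k\|. \tag{4.4}$$
Let $s^2=\mathrm{Var}\langle w,Y\rangle$. There are two cases.

Suppose that $s<1/10$. Then $w^\top\widehat\Sigma w\le1/50$, so $|w-T_2w|^2\le1/10$ and $T_2(w,w)\ge9/10$. On the range of $T_2$, the quadratic form of $\mathrm{Cov}Y$ is at most $(\frac15+\frac1{100})|z|^2\le|z|^2/4$. By Lemma 4(ii), $\|T_2\|^2=\mathrm{rank}\,T_2\le C\ell^3$. This gives (4.4) with $k=2$.

Suppose that $s\ge1/10$. By (4.2), Lemma 2 applies to $\langle w,Y-\mathbb EY\rangle/s$. So for some $k$ with $k_0<k\le k_1$,
$$|\kappa_k(Y)(w,\dots,w)|\ge(k-1)!\,(60R)^{-k}.$$
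Since $k>\ell$, we have $\sqrt d\le e^k$. Lemmas 1 and 4(i) then give $\|\kappa_k(Y)\|\le(k-1)!\,(C\ell^2)^k$. Together with (4.3) and $R=O(\ell^4)$, these two bounds give (4.4), for $C_3$ large.

*Step 5: the update makes progress.* The algorithm picks a $k$ satisfying (4.4) with probability at least $1/k_1$. By Lemma 3, it then finds $y$ with $\langle y,w\rangle>|y|/(2L)$ with probability at least $\exp(-Ck_1L^2)\ge\exp(-C\ell^{22})$. In that case the updated vector $v'$ satisfies
$$|u-v'|^2\le|u-v|^2-\frac{\alpha|u-v|}{4L^2}+\frac{\alpha^2}{16L^2}\le\alpha^2\Big(1-\frac1{16L^2}\Big),$$
where we used $\alpha/2\le|u-v|\le\alpha$. This proves the lemma. ∎

*Proof of Theorem 2.* Fix a heavy pair $(u,b)$. We have $b\ge\langle u,\mathbb EX\rangle\ge-1$. By Fact 1(b), $b\le\rho+3+2\log(1/\eta)\le B-1$. So the first line of Algorithm 1 picks $\hat b$ with $|\hat b-b|\le\rho$ with probability at least $\rho/(B+3)$.

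Initially $|u-v|=1=\alpha$. The loop has $O(L^2\log(1/\rho))=O(\ell^{13})$ iterations, each of which takes time $\exp(O(\ell^{11}))$. By Lemma 5, a run ends with $|u-v|\le\alpha\le\rho$ and $|\hat b-b|\le\rho$ with probability at least $\exp(-C\ell^{35})$. We perform $\lceil\exp(C\ell^{35})\log(1/\eta)\rceil$ independent runs. ∎

#### 4.1.2 Assembling the Polytope

Let $X$ have density $f_K$. The complete method is Algorithm 2.

---

**Algorithm 2** LearnPolytope$(m,\epsilon)$

1. Apply an affine map that makes $X$ rounded.
2. Let $r_0=C\log(2d/\epsilon)$ and $W=[-r_0,r_0]^d$. Set
$$r=r_0\sqrt d+1,\qquad\delta=\frac{\epsilon}{20m},\qquad\rho=\frac{\delta}{2r},\qquad\lambda=\frac\rho r,\qquad\eta=\lambda\delta .$$
3. Compute the list of Theorem 2, and let $N$ be its length. For each pair $(v,\hat b)$ in it, form the halfspace $H=\{x:\langle v,x\rangle\le\hat b+\rho r\}$.
4. Draw $\lceil(10N/\epsilon)\log(100N)\rceil$ fresh samples. Discard every $H$ that excludes a sample lying in $W$.
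5. Return the intersection $\widehat K$ of $W$ with the remaining halfspaces, mapped back to the original coordinates.

---

*Proof of Theorem 1.* We have $\ell=O(\log(md/\epsilon))$, so the running time is $\exp(O(\log^{35}(md/\epsilon)))$. Assume that the rounding succeeds. Work in the rounded coordinates, and scale $f$ so that $\int_Kf=1$.

Write $K=\bigcap_i\{x:\langle u_i,x\rangle\le b_i\}$ with $|u_i|=1$, and note that $b_i\ge-1$. Call $i$ *heavy* if $(u_i,b_i)$ is $(\rho,\eta)$-heavy, and *light* otherwise. Since $m\eta\le1/100$, with probability at least $0.99$ the list contains an approximation to every heavy pair. Assume that it does.

*The output covers most of $K$.* By Fact 1(b), $\Pr[X\notin W]\le\epsilon/10$. A halfspace $H$ with $\Pr[X\in W\setminus H]>\epsilon/(10N)$ survives Step 4 with probability at most $1/(100N)$. So with probability at least $0.99$,
$$\int_{K\setminus\widehat K}f\le\epsilon/5. \tag{4.5}$$

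*The output nearly satisfies the heavy constraints.* Let $(v,\hat b)$ approximate a heavy pair $(u_i,b_i)$. Every $x\in W$ has $|x|\le r-1$, and hence
$$\big|(\langle v,x\rangle-\hat b)-(\langle u_i,x\rangle-b_i)\big|\le\rho r .$$
The corresponding halfspace $H$ therefore contains $K\cap W$, so it survives Step 4. The same inequality shows that $\langle u_i,x\rangle\le b_i+2\rho r=b_i+\delta$ on $W\cap H$.

*The light constraints can be dropped.* For a vector $t=(t_i)$, define
$$K(t)=\{x\in W:\langle u_i,x\rangle\le b_i+t_i\text{ for all }i\},\qquad F(t)=\int_{K(t)}f .$$
By Fact 1(a), $F$ is log-concave. Now fix $t_i=\delta$ for heavy $i$ and $t_i=r$ for light $i$. With this choice the light constraints hold on all of $W$. By the previous paragraph, $\widehat K\subseteq K(t)$.

We compare $F(t)$ with $F(-\lambda t)$. In $K(-\lambda t)$, a heavy constraint is tightened by $\lambda\delta$. This removes mass at most $\lambda\delta$, because $\langle u_i,X\rangle$ has density at most $1$. A light constraint is tightened by $\lambda r=\rho$. By definition, this removes mass at most $\eta=\lambda\delta$. Since $F(0)=\Pr[X\in W]\ge0.9$, we get
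$$F(-\lambda t)\ge F(0)-m\lambda\delta\ge F(0)\,e^{-2m\lambda\delta}.$$

The origin is the convex combination of $-\lambda t$ and $t$ with weights $1/(1+\lambda)$ and $\lambda/(1+\lambda)$. Log-concavity gives $F(0)^{1+\lambda}\ge F(-\lambda t)F(t)^\lambda$, and so
$$F(t)\le F(0)\,e^{2m\delta}=F(0)\,e^{\epsilon/10}.$$
Finally, $\widehat K\setminus K\subseteq K(t)\setminus K(0)$ and $F(0)\le1$. Therefore
$$\int_{\widehat K\setminus K}f\le F(t)-F(0)\le\epsilon/5 .$$
Together with (4.5), this proves the theorem. The three failure events have total probability at most $0.03$. ∎

## 5 Conclusions

We have shown that a polyhedron with $m$ facets can be learned from log-concave samples in time quasi-polynomial in $m$, $d$ and $1/\epsilon$. This gives a class of high-dimensional log-concave distributions, containing all uniform distributions on polytopes with polynomially many facets, that can be learned far faster than by maximum likelihood.

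The main remaining question is whether polynomial time is possible for uniform samples. It is also open whether the output can be required to have only $m$ facets. Finally, our method detects jumps of the density and does not detect its creases. It would be interesting to extend it to log-densities with $m$ affine pieces, and to polytopes and tent densities that are specified by few vertices.

## Appendix

## A Learning Densities and Classifiers

The conclusion of Theorem 1 implies that
$$d_{\mathrm{TV}}(f_{\widehat K},f_K)=1-\frac{\int_{\widehat K\cap K}f}{\max\{\int_{\widehat K}f,\int_Kf\}}\le\epsilon. \tag{A.1}$$

*Proof of Corollary 1.* Apply (A.1) with $f\equiv1$. ∎

*Proof of Corollary 2.* Let $f$ be the density of the examples, and let $K$ be the target. With $O(1/\epsilon)$ examples we can conclude, correctly with probability $0.99$, either that $\int_Kf\le\epsilon$ or that $\int_Kf\ge\epsilon/2$. In the first case, output the empty set. In the second, the positive examples are samples from $f_K$, each obtained at expected cost $O(1/\epsilon)$. Theorem 1 then gives error at most $\epsilon$. ∎

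*Proof of Corollary 3.* We first find the support. We then fit the parameters by stochastic gradient descent on the likelihood, with gradients obtained by sampling, in the manner of [ADSSV19].

Run Algorithm 2 with accuracy $\epsilon'=(\epsilon/2d)^C$. Assume that it succeeds, and stay in its rounded coordinates. By Fact 1(c), the ball of radius $1/9$ around $\mathbb EX$ lies in $K$, and $|\log f(x)-\log f(\mathbb EX)|\le d$ on this ball. Since $\log f$ is quadratic, the true parameter $\theta^*=(a,A)$ lies in the convex set
$$\Theta=\{(a,A):|a|\le Cd,\ 0\preceq A\preceq Cd\,I\}.$$

Let $\varphi(x)=(x,-xx^\top/2)$. For $\theta\in\Theta$, let $p_\theta$ be the density on $\widehat K$ proportional to $e^{\langle\theta,\varphi(x)\rangle}$, so that $p_{\theta^*}=f_{\widehat K}$. The function $\theta\mapsto\mathrm{KL}(p_{\theta^*}\|p_\theta)$ is convex and has minimum $0$.

If $Z\sim p_\theta$ and $Z^*\sim p_{\theta^*}$, then $\varphi(Z)-\varphi(Z^*)$ is an unbiased estimate of its gradient, and has norm $O(r^2)$. So $J=\mathrm{poly}(d,r,1/\epsilon)$ steps of projected stochastic gradient descent give an averaged iterate $\hat\theta$ with expected divergence at most $\epsilon^2/1000$. By the inequalities of Markov and Pinsker, $d_{\mathrm{TV}}(p_{\hat\theta},p_{\theta^*})\le\epsilon/2$ with probability at least $0.99$.

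It remains to supply the samples. In place of $Z^*$ we use samples from $f_K$, which are within total variation distance $\epsilon'$ by (A.1). To generate $Z$, note that each halfspace defining $\widehat K$ has probability at least $0.9$ under $f_K$. By Fact 1(b), each of them contains the ball of radius $1/5$ around $\mathbb EX$. Linear programming therefore finds a ball of radius $1/5$ inside $\widehat K$. The polytope $\widehat K$ lies in the ball of radius $r$, and $\log p_\theta$ is concave and $\mathrm{poly}(d,r)$-Lipschitz on it. Hence $p_\theta$ can be sampled to total variation distance $\epsilon'$ with $\mathrm{poly}(d,1/\epsilon')$ evaluations [LV07].

These substitutions change the law of the whole run by at most $2J\epsilon'$. This is at most $0.01$ for $C$ large, because $r$ depends only logarithmically on $1/\epsilon'$. The output $p_{\hat\theta}$ is within $\epsilon/2+\epsilon'\le\epsilon$ of $f_K$. ∎

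## B A Statistical Query Lower Bound

A statistical query algorithm sees the data only through expectations of $[-1,1]$-valued functions, each returned up to an adversarial error called the tolerance. This is the standard model for methods based on moments.

**Proposition 1.** *Any statistical query algorithm with the guarantee of Theorem 1 for $m=1$ and $\epsilon=1/d$ either makes $2^{d^{\Omega(1)}}$ queries or uses tolerance $d^{-\Omega(\log d/\log\log d)}$.*

Let $\gamma$ be the standard Gaussian density, on $\mathbb R$ or on $\mathbb R^d$. For a function $p$ on $\mathbb R$ and a unit vector $u$, let $p^u(x)=\gamma(x)\,p(\langle u,x\rangle)/\gamma(\langle u,x\rangle)$. We use the following known result.

**Fact 4 ([DKS17]; [DK23, Chapter 8]).** *There is a $c>0$ such that the following holds for large $d$ and $k\le d^c$. Let $p$ be a density on $\mathbb R$ whose first $k$ moments equal those of $\gamma$, with $\chi^2(p,\gamma)\le1$. Any statistical query algorithm that distinguishes $\gamma$ from $p^u$, for unknown $u$, either makes $2^{d^c}$ queries or uses tolerance at most $d^{-ck}$.*

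*Proof of Proposition 1.* Let $d$ be large, and let $k=\lfloor c'\log d/\log\log d\rfloor$ for a small constant $c'$. Choose $b>1$ with $\int_b^\infty\gamma=4\epsilon$. For $0\le j\le k$, Cauchy–Schwarz gives
$$\mu_j:=\int_b^\infty x^j\gamma(x)\,dx\le2\sqrt\epsilon\,(2k)^{k/2}.$$

There is a unique polynomial $\pi$ of degree at most $k$ such that $q(x)=(1-x^2)_+^3\,\pi(x)$ satisfies $\int x^jq=\mu_j$ for $0\le j\le k$. Let $\Lambda$ be the sum of the absolute values of its coefficients. The standard coefficient bound for polynomials on an interval gives
$$\Lambda^2\le C^k\int(1-x^2)_+^3\pi^2\le C^k\Lambda\max_j\mu_j .$$
Thus $q$ is twice continuously differentiable, and $|q|,|q'|,|q''|\le(Ck)^k\sqrt\epsilon\le\epsilon^{1/4}$ when $c'$ is small.

It follows that $g=\gamma+q$ is positive and log-concave. By construction, $p=g\mathbf 1_{(-\infty,b]}$ is a density that matches the first $k$ moments of $\gamma$, and $\chi^2(p,\gamma)\le1$. The density $p^u$ equals $f_K$ for the log-concave function $f=g^u$ and the halfspace $K=\{x:\langle u,x\rangle\le b\}$, and $\int_Kf=1$.

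Run the learner. If the data come from $\gamma$, we may take $f=\gamma$ and $K=\mathbb R^d$, so a correct output has Gaussian measure at least $1-\epsilon$. If they come from $p^u$, then $f=\gamma$ outside $K$. A correct output therefore has Gaussian measure at most $(1-4\epsilon)+\epsilon$. Computing the Gaussian measure of the output requires no queries, so the learner distinguishes the two cases. Fact 4 completes the proof. ∎
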